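\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[textwidth=14.5cm,textheight=21cm,hmarginratio=1:1]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\En}{\mathcal E}
\newcommand{\GFF}{\mathrm{GFF}_0}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle#1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Level lines of the Gaussian free field in a measurable medium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the planar Gaussian free field of any bounded, measurable,
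uniformly elliptic conductivity has a level line. It is a simple curve,
it is determined by the field, and the field jumps across it by an amount
bounded above and below. It is the scaling limit of interfaces in
electrical networks, and its law is continuous under homogenization.
The estimates come from a stochastic form of Hadamard's variational formula.
\end{abstract}

\maketitle

\section{Introduction}

A conductivity on a planar domain $\Omega$ is a measurable field $A$ of
symmetric $2\times2$ matrices with $\Lambda^{-1}\le A\le\Lambda$. Its
Gaussian free field is the random distribution $\Psi$ with formal density
\[
  \exp\Bigl(-\frac12\int_\Omega A\nabla\Psi\cdot\nabla\Psi\Bigr).
\]
The field has no point values. Nevertheless, when $A$ is the identity,
Schramm and Sheffield \cite{SS1,SS2} found that it has level lines (see
also \cite{Du,WW,PW}). These are $\SLE_4$ curves, they are functions of
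the field, and the field jumps by $\sqrt{\pi/2}$ across them. The theory
extends to fields with a mass by absolute continuity \cite{MS,Pa}. Smooth
conductivities can be treated in the same way, since isothermal coordinates
and the Liouville substitution turn $\dv A\nabla$ into a Schr\"odinger
operator. That reduction differentiates $\det A$, so it is not available
for a general conductivity. Nor does it give bounds that survive when the
medium oscillates rapidly.

Hedenmalm and Nieminen \cite{HN} showed that Hadamard's variational formula
governs the way the free field is built up along a flow of domains, and
they proposed carrying the method over to conductivity operators. A version
for weighted graphs appears in \cite{HMP}, and the role of the formula in
$\SLE$ couplings is explained in \cite{IK}. Here we use Hadamard's formula
along random flows to construct level lines for \emph{every} conductivity.

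Give the field the boundary value $a>0$ on one arc and $0$ on the other.
We prove that there is a unique random simple curve, joining the ends of
the arcs, given which the field is a free field with zero boundary values
on one side and has nonnegative mean on the other. The curve is a function
of the field, and it is the limit of the interfaces in any sequence of
uniformly elliptic square networks approximating $A$
(Theorem~\ref{thm:main}). Its law is continuous under $G$-convergence of
$A$ (Corollary~\ref{cor:G}). The jump across it lies between
$\sqrt{\pi/(2\Lambda)}$ and $\sqrt{\pi\Lambda/2}$
(Theorem~\ref{thm:gap}). We also construct the first passage set and show
that all its holes are Jordan domains.

The closest earlier work is that of Aru, Lupu and Sep\'ulveda
\cite{ALS1,ALS2} on the Laplacian. From them we take the approximation by
Lupu's cable graphs \cite{Lu} and the idea of deriving uniqueness from
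positivity. The formalism of local sets is from \cite{SS2}, and exploration
martingales on cables were used in \cite{LW,DW}. For the Laplacian, the
regularity of the limiting curves is read off from $\SLE_4$. The main new
step is to prove it directly from ellipticity
(Proposition~\ref{prop:main}). This is a borderline matter, as $4$ is the
largest parameter for which $\SLE$ is simple, and our estimates gain only
a logarithm. We use $\SLE$ only to evaluate the jump.

Section~\ref{sec:pre} collects the potential theory we need.
Section~\ref{sec:had} gives Hadamard's formula for local sets and a
comparison principle. Section~\ref{sec:net} contains the estimates for
networks, and Section~\ref{sec:lines} the construction of the level lines.

\section{Preliminaries}
\label{sec:pre}

Conformal maps preserve the class of conductivities and the constant
$\Lambda$. Results for Jordan domains therefore follow from those for the
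square $\Omega=(0,1)^2\subset\C$, which we fix. Let $I$ be either the
closed bottom side or all of $\partial\Omega$, and let $J$ be the closure
of $\partial\Omega\setminus I$. The points of $I\cap J$ are called
\emph{corners}. A compact set $F\subset\overline\Omega$ is \emph{anchored}
if $F\cup\partial\Omega$ is connected. An open set is \emph{dyadic} if it
is the interior of a finite union of closed dyadic squares. The constants
$c,C,\alpha>0$ may depend on $\Lambda$, on $a$ and on fixed geometric data,
but not otherwise on the medium.

\subsection{The Green function}
\label{sec:green}

The word \emph{harmonic} refers to $-\dv A\nabla$. We write $G_U$ for the
Dirichlet Green function of $U$, extended by zero, and also for its
integral operator and its bilinear form. We put $G^F=G_{\Omega\setminus F}$.
We use Harnack's inequality, and the Caccioppoli and mean value
inequalities for nonnegative subharmonic functions. Since a planar
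continuum has capacity bounded below at every scale, the associated
diffusion also satisfies the following standard estimates (cf.\ \cite{LSW}).

\begin{enumerate}
\item[(i)] If a continuum of diameter at least $r$ meets the disc
$\mathbb D(w,r)$, then the diffusion started in that disc hits the
continuum before leaving $\mathbb D(w,2r)$ with probability at least $c$.
\item[(ii)] If a continuum crosses an annulus with radii $r<R$, then the
diffusion crosses the annulus, in either direction, without hitting the
continuum with probability at most $C(r/R)^\alpha$. We take $\alpha\le1$.
\item[(iii)] If $F$ is anchored and $d=\dist(w,F\cup\partial\Omega)$, then
\[
  G^F(z,w)\le C+C\log^+\frac{d}{|z-w|},\qquad G^F1(w)\le Cd^\alpha .
\]
\end{enumerate}

\subsection{Networks}
\label{sec:networks}

A \emph{network} of mesh $\delta=2^{-n}$ consists of those edges of
$\delta\mathbb Z^2$ in $\overline\Omega$ which do not lie in
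$\partial\Omega$, with conductances in $[1/(2\Lambda),2\Lambda]$. Each
edge is regarded as a cable, that is, a segment with uniformly distributed
resistance. The Dirichlet form is denoted by $\En$. Functions on a network
are viewed as distributions by giving each interior vertex the mass
$\delta^2$. The estimates of Section~\ref{sec:green} hold at scales above
$\delta$, with $|z-w|+\delta$ in place of $|z-w|$ (cf.\ \cite{De}).

We say that networks with $\delta\to0$ \emph{converge to} $A$ if their
forms $G_U(f,g)$ converge to those of $A$ for all dyadic $U\subset\Omega$
and all continuous $f,g$. For a sequence of conductivities the same
condition is $G$-convergence \cite{JKO}.

Every $A$ is a limit of networks. Indeed, $A$ is a $G$-limit of piecewise
constant conductivities. A constant one is the limit of fine laminates of
two scalar phases in $[1/(2\Lambda),2\Lambda]$, whose arithmetic and
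harmonic means are its eigenvalues. Scalar conductivities can be smoothed
and then sampled on the lattice.

Let networks converge to $A$, and let anchored subsets $F_n$ of their
cables converge to $F$ in the Hausdorff metric. Then
\begin{equation}\label{eq:cara}
  G^{F_n}(f,g)\to G^F(f,g).
\end{equation}
To see this, take a dyadic $U\Subset\Omega\setminus F$ containing all
points farther than $\eps$ from $F\cup\partial\Omega$. By (iii) and the
maximum principle, replacing either domain by $U$ causes an error
$O(\eps^\alpha)$.

Limits of nonnegative harmonic functions on these networks are harmonic
for $A$. Locally, such functions are Green potentials of measures of
bounded mass carried by a surrounding contour, and the Green functions
converge uniformly off the diagonal.

\subsection{The free field}

We write $\GFF(U)$ for the centred Gaussian field with covariance $G_U$.
Fix $a>0$. Our field $\Phi$ is a $\GFF(\Omega)$ plus $a$ times the
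harmonic measure of $I$. We regard it as an element of $H^{-2}(\C)$; it
may also be paired with measures of finite energy. For open
$U\subset\Omega$ we have the Markov decomposition $\Phi=\Phi^U+\Phi_U$
into independent parts, where $\Phi^U$ is a $\GFF(U)$ and $\Phi_U$ is
harmonic in $U$.

The same definition on a network gives a continuous function $\phi$ on the
cables. It has the strong Markov property \cite{Lu}: after an exploration
has revealed $\phi$ on a compact set $B$, the field is a $\GFF$ off $B$
plus the harmonic extension $h_B$ of the revealed and boundary values.

\section{Hadamard's formula and local sets}
\label{sec:had}

\subsection{Hadamard's formula for random sets}

A random anchored set $F$, coupled with $\Phi$, is a \emph{local set} with
\emph{mean} $h$ if $h$ is a random distribution, harmonic in
$\Omega\setminus F$, and $\Phi-h$ is a $\GFF(\Omega\setminus F)$
conditionally on $(F,h)$.

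Suppose that $(F,h)$ and $(F',h')$ are local, that $F\subset F'$, and that
the defining property of $(F',h')$ still holds when we also condition on
$(F,h)$. Let $\mu$ be a measure of finite energy which depends only on
$(F,h)$ and on independent randomness. Computing the Laplace transform of
$\ip{\Phi,\mu}$ in two ways gives, for real $\theta$,
\begin{equation}\label{eq:H}
  \Ex\Bigl[e^{\theta\ip{h'-h,\mu}-\theta^2T/2}\Bigm|F,h,\mu\Bigr]=1,
  \qquad T:=(G^F-G^{F'})(\mu,\mu).
\end{equation}
In particular,
\begin{equation}\label{eq:tail}
  \Prob\bigl(|\ip{h'-h,\mu}|>s,\ T\le t\bigr)\le2e^{-s^2/(2t)}.
\end{equation}
Thus the variation of the Green function is the clock of the conditional
mean. For smooth deterministic flows, this is the interpretation of
Hadamard's formula given in \cite{HN}. The same identities hold on
networks. When cables are explored continuously, $\ip{h_B,\mu}$ is a
continuous martingale whose quadratic variation is the decrease of
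$G^B(\mu,\mu)$ \cite{LW,DW}.

The next criterion is that of \cite[Section~3]{SS2}. Its proof uses only
the Markov property.

\begin{lem}\label{lem:local}
Let $\xi$ be a random element which determines an anchored set $F$.
Suppose that, for each dyadic $U\Subset\Omega$, the conditional law of
$\xi$ given $\Phi$, restricted to $\{F\cap\overline U=\emptyset\}$,
depends only on $\Phi_U$. Then there is a distribution $h$, determined by
$(\Phi,F)$ and harmonic off $F$, such that $\Phi-h$ is a
$\GFF(\Omega\setminus F)$ given $(\xi,h)$. Conversely, a local set
satisfies the hypothesis with $\xi=(F,h)$.
\end{lem}

\begin{proof}
Let $U_j$ be the interior of the union of the closed dyadic squares of
generation $j$ contained in $\Omega\setminus F$. Splitting according to
the value of $U_j$, we see that $\Phi-\Phi_{U_j}$ is a $\GFF(U_j)$ given
$(\xi,\Phi_{U_j})$. These $\sigma$-fields decrease, so $\Phi_{U_j}$ is a
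backward martingale. Its limit $h$ has the required properties because
$G_{U_j}\uparrow G^F$. For the converse, on
$\{F\cap\overline U=\emptyset\}$ the field $\Phi^U$ is the $U$-component
of $\Phi-h$. It is therefore a $\GFF(U)$ given $(F,h,\Phi_U)$.
\end{proof}

\subsection{A comparison principle}

\begin{prop}\label{prop:comp}
Let $(F_1,h_1)$ and $(F_2,h_2)$ be local sets which are conditionally
independent given $\Phi$, and suppose that $h_1,h_2\ge0$. Then, almost
surely, $F_2$ meets no component of $\Omega\setminus F_1$ on which
$h_1=0$.
\end{prop}

\begin{proof}
The hypothesis of Lemma~\ref{lem:local} passes to a product of conditional
laws. Hence $F=F_1\cup F_2$ is local, with a mean $h$, and \eqref{eq:H}
applies to each inclusion $F_i\subset F$.

We first show that $h\ge0$ off $F$. Fix $z\in\Omega$ and run an independent
diffusion $X$ from $z$. Let $S^i$ be its hitting time of
$F_i\cup\partial\Omega$, and $S^i_\eps$ the first time it is within $\eps$
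of that set. Let $S$ and $S_\eps$ be the minima over $i=1,2$. Consider
the event
\[
  E_i=\{0<S_\eps=S_\eps^i\}.
\]
Let $w=X(S^i_\eps)$, and let $\mu$ be harmonic measure from $w$ on
$\partial\mathbb D(w,\eps/2)$. This measure depends only on $F_i$ and $X$.
On $E_i$ the disc $\mathbb D(w,\eps)$ misses $F$, so
\[
  h(w)\ge h(w)-h_i(w)=\ip{h-h_i,\mu}.
\]
By (iii) we have $G^{F_i}\mu\le C$. Hence, on $E_i$,
\[
  T=(G^{F_i}-G^F)(\mu,\mu)\le Cp,
\]
where $p$ is the probability that the diffusion from $w$ hits $F$ strictly
before $F_i\cup\partial\Omega$. Since $S^i_\eps\uparrow S^i$,
\[
  \Ex[p;E_i]\le\Prob(S^i_\eps\le S<S^i)\to0\qquad(\eps\to0).
\]
By \eqref{eq:tail}, the variables $1_{E_i}\ip{h-h_i,\mu}$ are uniformly
sub-Gaussian and tend to $0$ in probability. They therefore tend to $0$
in $L^1$. For $z\notin F$, the value $h(z)$ is the average of
$h(X(S_\eps))$ over the diffusion. It follows that $h(z)\ge0$ almost
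surely on $\{z\notin F\}$.

Next, let $O$ be a rational disc with closure in $\Omega\setminus F_1$,
and put $V=O\setminus F_2$. The zero-boundary fields $\Phi-h_2$ and
$\Phi-h$ have the same $V$-component, because their difference is harmonic
in $V$. The remainders have conditional covariances $G^{F_2}-G_V$ and
$G^F-G_V$. These are locally bounded on $O\times O$ and vanish when a
variable lies in $F_2$. So in $O$ the distribution $h-h_2$ is a function
which vanishes on $F_2$. Since $h_2\ge0$, and $h\ge0$ in $V$, we conclude
that $h\ge0$ in all of $\Omega\setminus F_1$.

Finally, let $W$ be a component on which $h_1=0$. In $W$, the distribution
$h$ is nonnegative and has conditional expectation zero given $(F_1,h_1)$.
So it vanishes there, and \eqref{eq:H} gives $G_W=G_{W\setminus F_2}$.
If the anchored set $F_2$ met $W$, it would contain a nontrivial continuum
in $W$, and this would contradict (i).
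\end{proof}

\section{The positive cluster of a network}
\label{sec:net}

For the field $\phi$ on a network, let $K$ be the union of $I$ and the
closure of the set of points joined to $I$ by a path on which $\phi>0$.
The field is a Brownian bridge on each cable, so almost surely $K$ meets
$J$ only at the corners. For $Z\subset K$, the \emph{dangling set} $D(Z)$
consists of the points of $K\setminus Z$ from which every path in $K$ to
$I$ meets $Z$.

\begin{prop}\label{prop:main}
Fix $r>0$. As first $\delta\to0$ and then $\eps\to0$, the following hold
with probability tending to one, uniformly over all networks.
\begin{enumerate}
\item[(a)] Any two points of $K$ at distance at most $\eps$ are joined in
$K$ by a path of diameter at most $r$. Every point of $K$ within $\eps$
of $J$ is within $r$ of a corner.
\item[(b)] For every connected $Z\subset K$ of diameter at most $\eps$,
the set $D(Z)$ lies within distance $r$ of $Z$.
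\end{enumerate}
\end{prop}

Thus the cluster does not nearly touch itself, and it has no narrow necks.
Both proofs rest on positivity. If an exploration has revealed
$B\subset K$, then $h_B\ge0$ and $h_K\ge0$. So for $\mu\ge0$ and
$\theta>0$, formula \eqref{eq:H} with $-\theta$ in place of $\theta$ gives
\begin{equation}\label{eq:lap}
  \Ex\bigl[e^{-\theta^2T/2}\bigm|B,h_B\bigr]\ge e^{-\theta\ip{h_B,\mu}},
  \qquad T=(G^B-G^K)(\mu,\mu).
\end{equation}

\subsection{Local connectivity}

Fix small closed squares $R$ and $R'$ with dyadic vertices, with $R$ in
the interior of $R'$. They may extend outside $\Omega$. Fix also $s>0$.
A \emph{strand} is a continuum in $R$ of diameter at least $s$. A
component of $K\cap R'$ is \emph{long} if it contains a strand.

\begin{lem}\label{lem:strand}
As first $\delta\to0$ and then $\eps\to0$, the probability that two strands
in different long components are within $\eps$ of each other tends to zero.
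If $R'$ misses $I$, the same holds for the probability that a strand of
$K$ is within $\eps$ of $J$.
\end{lem}

\begin{proof}
Let $B_0$ consist of $I$ and the component of $K\cap R'$ meeting it, if
there is one. Then reveal, one at a time, components of $K\cap R'$ or of
$K\setminus R'$ adjacent to the revealed set. Let $B_j$ be the revealed
set when the $j$th new long component has been completed, and let $B_j=K$
if that never happens. The sequence $M_j=\ip{h_{B_j},1}$ is a nonnegative
martingale with expectation at most $a$.

Condition on the exploration up to $B=B_j$. Let $u$ equal $h_B$ on the
unexplored cables, and $0$ on $B$ and outside $\Omega$. In the interior of
$R'$, the exploration has stopped only at zeros of $\phi$. Hence $u$ is
continuous and subharmonic there.

Let $v$ be the probability of reaching an unexplored interior vertex in
$R$ before $B\cup\partial\Omega$. Then $v=G^B\mu$, where $\mu\ge0$ is
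carried by these vertices. Choose a cutoff $\chi$ which equals $1$ near
$R$ and is supported in the interior of $R'$. Since $u$ is harmonic off
$B$, we have $\En(u,\chi v)=0$, and so
\[
  \ip{h_B,\mu}=\En(\chi u,v)-\En(u,\chi v).
\]
The right side is the integral over the cables of $\chi'(uv'-vu')$. Near
the support of $\chi'$, both $u$ and $v$ are nonnegative and subharmonic,
and $v\le1$. The Caccioppoli and mean value inequalities give
\begin{equation}\label{eq:flux}
  \ip{h_B,\mu}\le C\ip{u,1}\le CM_j .
\end{equation}

The quantity $T$ in \eqref{eq:lap} is the energy of $G^B\mu-G^K\mu$. This
function equals $v$ on $K$ and vanishes on $B\cup\partial\Omega$. If a
further long component exists, the function equals $1$ on a lattice path
of diameter at least $s/2$, and so $T\ge c$. By \eqref{eq:lap} and
\eqref{eq:flux}, the conditional probability that there is no further long
component is at least
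\[
  e^{-C\theta M_j}-e^{-c\theta^2/2}.
\]
For each $m$, a large $\theta$ makes this bounded below on $\{M_j\le m\}$.
Since $\Prob(\sup_jM_j>m)\le a/m$, the number $N$ of long components is
tight.

Suppose now that a strand of $K\setminus B$ comes within $\eps$ of a
continuum in $B\cup J$ of diameter at least $s$. Then all concentric
lattice squares around the place of approach, with radii between $C\eps$
and $cs$, meet both sets. The function oscillates by $1$ on each of them,
so $T\ge c\log(1/\eps)$ for small $\eps$. By \eqref{eq:lap} with
$\theta=(\log(1/\eps))^{-1/2}$, this has conditional probability at most
$CM_j\theta$. For every $k$, the probabilities in the lemma are therefore
at most
\[
  \Prob(N>k)+C(k+1)(\log(1/\eps))^{-1/2}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}(a)]
Choose finitely many pairs $R\subset R'$, with diameters less than $r/2$,
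such that the middle halves of the squares $R$ cover $\overline\Omega$.
Since $K$ is connected and has diameter at least $1$, every point of $K$
in or near such a middle half lies on a strand of $K$, provided that $s$
is small. Now apply Lemma~\ref{lem:strand} to each pair.
\end{proof}

\subsection{Absence of narrow necks}

The idea is that a neck which can lead to a large dangling set can also
lead to one of each intermediate size. Each size accounts for a comparable
amount of harmonic measure, and the total harmonic measure is at most one.

\begin{proof}[Proof of Proposition~\ref{prop:main}(b)]
We may take $\eps$ dyadic. Consider closed squares of side $4\eps$, called
\emph{blocks}, placed periodically with period $8\eps$. There are $64$
translates of this family by $\eps\mathbb Z^2$, and every set of diameter
at most $\eps$ lies in a block of one of them. We fix one family. A
\emph{piece} is a component of the intersection of $K$ with a block. It
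suffices to show that, with high probability, no piece has a dangling set
containing a path of diameter $r/2$.

\smallskip
\emph{Step 1: primary pieces.}
Call a piece \emph{primary} if it does not lie in the dangling set of
another piece. The dangling set of any piece is contained in that of a
primary one.

Distinct primary pieces $Z,Z'$ have disjoint dangling sets. Otherwise,
follow a path to $I$ from a common point until it first meets $Z\cup Z'$,
say in $Z$. As $Z$ is connected and primary, we can continue to $I$
without meeting $Z'$, which is a contradiction.

Label each piece by its first lattice vertex. For a given label, the set
$B=K\setminus D(Z)$ can be explored: reveal $Z$ inside its block, and then
everything that can be reached from $I$ without passing through $Z$. This
exploration also decides whether the label belongs to a primary piece.
Below, $\sum_Z$ is a sum over labels, and every event and expectation is
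restricted to the event that the label belongs to a primary piece.

Starting from $B$, explore $D(Z)$ continuously. Let $M$ be the martingale
of conditional expectations of $\delta^2\sum_{x\notin B}\phi(x)$. It is
continuous and nonnegative. Denote its initial value by $m_Z$. Its final
value is $\delta^2\sum_{x\in D(Z)}\phi(x)$, and its total quadratic
variation is
\[
  T_Z=(G^B-G^K)(1,1).
\]
By the disjointness of the dangling sets,
\begin{equation}\label{eq:summ}
  \sum_Z\Ex\,m_Z\le\Ex\ip{h_K,1}\le a .
\end{equation}

\smallskip
\emph{Step 2: the clocks are summable.}
Let $\omega(z)$ be the probability that the diffusion from $z$ first hits
$K\cup\partial\Omega$ in $D(Z)$. Put $W_Z=\ip{\omega,1}$, so that
$\sum_ZW_Z\le1$. The strong Markov property of the diffusion gives
\[
  T_Z\le W_Z\sup_{p\in D(Z)}G^B1(p).
\]
We claim that $G^B1(p)\le CW_Z$ for $p\in D(Z)$. Let
$d=\dist(p,B\cup\partial\Omega)$. If $d\le100\delta$, then
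$G^B(z,p)\le\omega(z)G^B(p,p)\le C\omega(z)$, and the claim follows.

If $d>100\delta$, then $D(Z)$ contains a path from $p$ to distance $d/2$.
So $\omega\ge c$ on $\mathbb D(p,d/4)$ by (i), and $W_Z\ge cd^2$. By (iii),
this disc contributes at most $Cd^2$ to $G^B1(p)$. Outside the disc,
$G^B(z,p)$ is at most $C$ times the probability of reaching the disc before
$B\cup\partial\Omega$, and this is at most $C\omega(z)$. The claim follows
again. Consequently,
\begin{equation}\label{eq:sumT}
  \sum_Z\Ex\sqrt{T_Z}\le C .
\end{equation}

\smallskip
\emph{Step 3: the initial values are small.}
Put $s_0=\eps^{\alpha/2}$. Let $Y$ be the average of $\phi$ over the square
of side $20\eps$ concentric with the block of $Z$. Let $H$ be its
conditional expectation given the exploration of $B$. Outside the block,
the function which equals $h_B$ off $B$ and $0$ on $B$ is nonnegative and
subharmonic, except along $I$, where it vanishes. By the mean value
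inequality it is at most $CH$ at distance $\eps$ from the block.

The connected set $B\cup\partial\Omega$ meets the block, so (ii) yields
$m_Z\le C\eps^\alpha H$. Hence $m_Z>s_0$ implies $H\ge2c\eps^{-\alpha/2}$.
Conditionally, $Y$ is Gaussian with mean $H$ and variance at most
$C\log(1/\eps)$. Using \eqref{eq:summ}, we get
\[
  \sum_Z\Prob\bigl(m_Z>s_0,\ Y<c\eps^{-\alpha/2}\bigr)
  \le\frac a{s_0}\exp\Bigl(-\frac{c\,\eps^{-\alpha}}{\log(1/\eps)}\Bigr).
\]
Unconditionally, each of the $O(\eps^{-2})$ averages $Y$ is Gaussian with
bounded mean and variance at most $C\log(1/\eps)$. With high probability,
none of them exceeds $c\eps^{-\alpha/2}$. Therefore
\begin{equation}\label{eq:maxm}
  \Prob\bigl(\max_Zm_Z>s_0\bigr)\to0 .
\end{equation}

\smallskip
\emph{Step 4: all clocks are small.}
Let $q(s)=\sum_Z\Prob(m_Z\le s_0,\ \sup M\ge s)$. The
Burkholder--Davis--Gundy inequality and \eqref{eq:sumT} give
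\begin{equation}\label{eq:q}
  \int_{s_0}^\infty q(s)\,ds\le\sum_Z\Ex\sup|M-m_Z|\le C .
\end{equation}
Fix $t>0$ and $s\ge s_0$. On its own clock, $M$ is a Brownian motion which
stays nonnegative up to time $T_Z$. If $m_Z\le s_0$ and $T_Z>t$, there are
two possibilities. Either it stays in $[0,s]$ during $[t/4,t/2]$, or it
hits $s$ before time $t/2$ and then stays nonnegative for a further time
$t/2$. Hence
\[
  \sum_Z\Prob(m_Z\le s_0,\ T_Z>t)
  \le Ce^{-ct/s^2}\sum_Z\Prob(T_Z>t/4)+\frac{Cs}{\sqrt t}\,q(s).
\]
The sum on the right is at most $C/\sqrt t$, by \eqref{eq:sumT}. Integrate
against $ds/s$ over $[s_0,1]$ and use \eqref{eq:q}. This gives
\[
  \sum_Z\Prob(m_Z\le s_0,\ T_Z>t)\le\frac{C(t)}{\log(1/s_0)} .
\]
Together with \eqref{eq:maxm}, it shows that $\max_ZT_Z\to0$ in
probability.

\smallskip
\emph{Step 5: conclusion.}
Suppose that (a) holds with $(r/30,r')$ in place of $(r,\eps)$. This has
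probability close to one for a small fixed $r'$. If $D(Z)$ contains a path
of diameter $r/2$, choose a point $p$ on it at distance at least $r/20$
from the block and from the corners. Every point of $K$ in
$\mathbb D(p,r')$ is joined to $p$ in $K\setminus Z$, and so it lies in
$D(Z)$. Thus this disc misses $B\cup\partial\Omega$.

It follows that $G^B1\ge c(r')^2$ on $\mathbb D(p,r'/2)$. By (i), the
diffusion started in $\mathbb D(p,r'/4)$ first hits $K$ inside
$\mathbb D(p,r'/2)$ with probability at least $c$. Hence
$T_Z\ge c(r')^4$. By Step 4, the probability that this happens for some
primary $Z$ tends to zero.
\end{proof}

\section{Level lines via Hadamard's formula}
\label{sec:lines}

\subsection{Construction}

Let $I$ be the bottom side. A \emph{level line} of $\Phi$ is a random
simple arc $\eta\subset\overline\Omega$ with the following properties:
\begin{enumerate}
\item[(a)] It joins the two corners and is otherwise disjoint from $J$.
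\item[(b)] It is a local set with mean $h\ge0$.
\item[(c)] We have $h=0$ in the Jordan domain $W$ bounded by $\eta\cup J$.
\end{enumerate}
Note that no value is prescribed for the jump.

For a sequence of networks, let $W_n$ be the component of
$\Omega\setminus K_n$ adjacent to $J$. The \emph{interface} $\eta_n$ is
the part of the boundary curve of $W_n$ which runs along $K_n$. We compare
curves in the uniform distance, modulo reparametrization.

\begin{thm}\label{thm:main}
For every conductivity $A$ and every $a>0$, the field $\Phi$ has a level
line $\eta$. It is unique, and $(\eta,h)$ is a measurable function of
$\Phi$. For any networks converging to $A$, the triples
$(\phi_n,\eta_n,h_{\eta_n})$ converge in law to $(\Phi,\eta,h)$.
\end{thm}

We first turn Proposition~\ref{prop:main} into a statement about curves.

\begin{lem}\label{lem:jordan}
Let $K_n$ be deterministic clusters. Suppose that for each $r>0$ there is
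$\eps>0$ such that conclusions \textup{(a)} and \textup{(b)} of
Proposition~\ref{prop:main} hold for all large $n$. Let $W_n$ be
components of $\Omega\setminus K_n$ containing a fixed disc, and let $f_n$
be Riemann maps from the unit disc onto $W_n$ sending $0$ to the centre of
that disc. Then a subsequence of $f_n$ converges uniformly on the closed
unit disc to an injective map.
\end{lem}

\begin{proof}
By (a), the sets $K_n\cup J$ are uniformly locally connected, and hence so
are the sets $\C\setminus W_n$. For uniformly bounded domains containing a
fixed disc, this implies that the Riemann maps are equicontinuous on the
closed disc \cite[Section~2.2]{Po}. Let $f$ be a subsequential limit. It
is conformal inside, so it is not constant on any boundary arc.

Suppose that $f(\zeta_1)=f(\zeta_2)$ for distinct points of the circle.
Join $f_n(\zeta_1)$ to $f_n(\zeta_2)$ by a simple arc $Z_n\subset K_n\cup J$,
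possibly a point, with diameter tending to zero. Together with the image
of the chord $[\zeta_1,\zeta_2]$, it forms a Jordan curve. The images of
the two parts of the disc lie on opposite sides of this curve. The image
of each of the two boundary arcs contains a point whose distance from
$Z_n$ stays bounded below. These two points lie in different components
of $(K_n\cup J)\setminus Z_n$.

If $Z_n$ meets $\partial\Omega$, enlarge it by the shortest boundary arc
containing $Z_n\cap\partial\Omega$. Then $\partial\Omega\setminus Z_n$ is
connected, so one of the two points is separated from it by $Z_n$. That
point lies in $D(Z_n\cap K_n)$. The set $Z_n\cap K_n$ is connected, since
$J$ is attached to $K_n$ only at the corners. This contradicts (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take networks converging to $A$. The interface can be explored by following
the boundary of $K_n$ and turning back at each zero of $\phi_n$. The cables
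in $W_n$ touch it only at zeros. So $h_n:=h_{\eta_n}$ is nonnegative and
vanishes in $W_n$.

The fields $\phi_n$, and their conditional expectations $h_n$, are bounded
in mean square in $H^{-1}(\C)$ and supported in $\overline\Omega$. They
are therefore tight in $H^{-2}(\C)$. Let $\eps_{n,k}$ be the supremum of
those $\eps\le1$ for which the conclusions of Proposition~\ref{prop:main}
hold with $r=1/k$. Pass to a subsequence and use Skorokhod's
representation. We may then assume that $\phi_n\to\Phi$, that $h_n\to h$,
that $\eta_n\to\eta$ in the Hausdorff metric, and that each $\eps_{n,k}$
has a positive limit, all almost surely.

By Proposition~\ref{prop:main}(a), the domains $W_n$ contain a fixed disc
near the top side. By Lemma~\ref{lem:jordan}, every subsequence of their
boundary curves has a further subsequence converging uniformly to a Jordan
curve. That curve must be $\eta\cup J$. So $\eta$ is a simple arc meeting
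$J$ only at its ends, and $\eta_n\to\eta$ as curves.

Clearly $h\ge0$, and $h=0$ in $W$. By Section~\ref{sec:networks}, $h$ is
harmonic off $\eta$. For a test function $f$ we have
\[
  \Ex\bigl[e^{i\ip{\phi_n-h_n,f}}\bigm|\eta_n,h_n\bigr]
  =e^{-G^{\eta_n}(f,f)/2},
\]
and by \eqref{eq:cara} this identity passes to the limit. Thus $\eta$ is
a level line.

Now take two level lines $\eta^1,\eta^2$, conditionally independent given
$\Phi$, with domains $W^1,W^2$. By Proposition~\ref{prop:comp}, the arc
$\eta^2$ misses $W^1$. The two domains overlap near the top side, so
$W^1\subset W^2$. By symmetry they are equal, and $\eta^1=\eta^2$. This
proves that $\eta$ is a function of $\Phi$ and that it is unique.
Lemma~\ref{lem:local} shows that $h$ is a function of $\Phi$ as well. All
subsequential limits thus have the same law, which gives the convergence.
\end{proof}

The same argument describes the whole cluster. For the Laplacian, the set
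below is the first passage set of \cite{ALS1}.

\begin{thm}\label{thm:fps}
Let $I=\partial\Omega$. There is a unique local set $F\supset\partial\Omega$
whose mean is a nonnegative measure carried by $F$. It is a function of
$\Phi$, and it is the limit in law of $K_n$ for any networks converging to
$A$. Every component of $\Omega\setminus F$ is a Jordan domain.
\end{thm}

\begin{proof}
Take a subsequential limit of $(\phi_n,K_n,h_{K_n})$ as above. It gives a
local set $F$ of the stated kind. Each component of $\Omega\setminus F$ is
the Carath\'eodory limit of components of $\Omega\setminus K_n$, so it is
a Jordan domain by Lemma~\ref{lem:jordan}. By Proposition~\ref{prop:comp},
two conditionally independent sets of this kind contain each other.
\end{proof}

\subsection{Dependence on the medium}

\begin{cor}\label{cor:G}
If conductivities $A_k$ with a common constant $\Lambda$ $G$-converge to
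$A$, then their triples $(\Phi,\eta,h)$ converge in law to that of $A$.
\end{cor}

\begin{proof}
Convergence of the Green forms and convergence in law are both metrizable.
For each $k$, choose a network of mesh less than $1/k$ whose Green forms
and whose triple are within $1/k$ of those of $A_k$. These networks
converge to $A$, so Theorem~\ref{thm:main} applies to them.
\end{proof}

\subsection{The height gap}

We recall the result for the Laplacian \cite{SS2,WW}, with
$\lambda=\sqrt{\pi/8}$. A free field with boundary values $0$ and $a$ on
complementary arcs determines an $\SLE_4(\rho)$ curve between their ends,
where $\rho=a/\lambda-2$. This curve is simple, avoids the interior of the
zero arc, and is a local set. Its mean is the bounded harmonic function
with the original boundary values, with the value $0$ on the side of the
curve facing the zero arc, and with the value $2\lambda$ on the other side.
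By uniqueness, it is our level line.

\begin{thm}\label{thm:gap}
For every conductivity, the mean $h$ of the level line is a bounded
function. At every point $z\in\eta\cap\Omega$, all limiting values of $h$
from $\Omega\setminus\overline W$ lie in
\[
  \bigl[\,2\lambda\Lambda^{-1/2},\ 2\lambda\Lambda^{1/2}\,\bigr].
\]
If $A$ is continuous at $z$, the limit is $2\lambda(\det A(z))^{-1/4}$.
\end{thm}

\begin{proof}
Suppose first that $A$ is smooth and equals the identity near
$\partial\Omega$. In isothermal coordinates, $A$ becomes the scalar
$\sigma=\sqrt{\det A}$. Then $\psi=\sqrt\sigma\,\Phi$ is the free field of
$-\Delta+q$, where $q=\Delta\sqrt\sigma/\sqrt\sigma$ is smooth and has
compact support. Multiplication by $q$ is a Hilbert--Schmidt map from
$H^1_0$ to $H^{-1}$. By the Feldman--H\'ajek theorem, the law of $\psi$
is equivalent to that of the ordinary free field with the same boundary
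values. So the $\SLE_4(\rho)$ curve $\eta$ and its mean $k$ are defined as
functions of $\psi$.

Let a tilde indicate objects belonging to $-\Delta+q$. The two Markov
decompositions in a dyadic set $U$ are related by
\[
  \tilde\psi_U=\psi_U-\tilde G_U(q\psi_U),\qquad
  \psi_U=\tilde\psi_U+G_U(q\tilde\psi_U).
\]
The event $\{\eta\cap\overline U=\emptyset\}$, and the curve on this event,
are functions of $\psi_U$, and hence of $\tilde\psi_U$. By
Lemma~\ref{lem:local}, $\eta$ is local for $\Phi$. Letting $U$ exhaust the
complement of $\eta$, we find that its mean is
\[
  h=\sigma^{-1/2}\bigl(k-\tilde G^{\eta}(qk)\bigr).
\]
This is a bounded function which vanishes in $W$. On the other side it is
harmonic, with boundary values $a$ on $I$ and $g=2\lambda(\det A)^{-1/4}$
on $\eta$. Thus $\eta$ is the level line, and
$0\le h\le\max(a,2\lambda\Lambda^{1/2})$.

If $g_1\le g\le g_2$ on a disc $\mathbb D(w,s)\subset\Omega$ with
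$w\notin\overline W$, then (ii) gives
\begin{equation}\label{eq:gap}
  g_1-C\Bigl(\frac{\dist(w,\eta)}{s}\Bigr)^{\alpha}\le h(w)\le
  g_2+C\Bigl(\frac{\dist(w,\eta)}{s}\Bigr)^{\alpha}.
\end{equation}
The constants do not depend on the smoothness of $A$.

For general $A$, replace $A$ by the identity near $\partial\Omega$ and
mollify. These conductivities converge to $A$ almost everywhere, and hence
in the sense of $G$-convergence. By Corollary~\ref{cor:G}, the bound on
$h$ and the inequalities \eqref{eq:gap} pass to the limit. Finally,
$\Lambda^{-2}\le\det A\le\Lambda^2$, and near a point of continuity the
approximations are uniformly close to $A(z)$. This gives both assertions.
\end{proof}

For instance, let $A$ be periodic, or stationary and ergodic, with
homogenized matrix $\bar A$. By Corollary~\ref{cor:G}, the level line in
the medium $A(\cdot/\eps)$ converges in law, as a curve, to that of
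$\bar A$. After the linear map $\bar A^{-1/2}$, the limit is
$\SLE_4(\rho)$ with $\rho=a(\det\bar A)^{1/4}/\lambda-2$.

\begin{rem}
(a) Where $A$ is discontinuous, we have bounded the jump but not
identified it. We do not know whether it equals $2\lambda(\det A)^{-1/4}$
almost everywhere with respect to harmonic measure on $\eta$, or even
whether $h$ is determined by the curve alone.

(b) We have not determined the dimension of $\eta$. It is natural to ask
whether it equals $3/2$ in every medium.
\end{rem}

\begin{thebibliography}{99}

\bibitem{ALS1} J. Aru, T. Lupu, A. Sep\'ulveda, \emph{First passage sets of
the 2D continuum Gaussian free field}, Probab. Theory Related Fields 176
(2020).

\bibitem{ALS2} J. Aru, T. Lupu, A. Sep\'ulveda, \emph{The first passage
sets of the 2D Gaussian free field: convergence and isomorphisms}, Comm.
Math. Phys. 375 (2020).

\bibitem{De} T. Delmotte, \emph{In\'egalit\'e de Harnack elliptique sur les
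graphes}, Colloq. Math. 72 (1997).

\bibitem{DW} J. Ding, M. Wirth, \emph{Percolation for level-sets of
Gaussian free fields on metric graphs}, Ann. Probab. 48 (2020).

\bibitem{Du} J. Dub\'edat, \emph{SLE and the free field: partition
functions and couplings}, J. Amer. Math. Soc. 22 (2009).

\bibitem{HMP} H. Hedenmalm, P. Mozolyako, D. Panov, \emph{Discrete Gaussian
free field via Hadamard's formula}, arXiv:2603.14776.

\bibitem{HN} H. Hedenmalm, P. J. Nieminen, \emph{The Gaussian free field
and Hadamard's variational formula}, arXiv:1201.0377.

\bibitem{IK} K. Izyurov, K. Kyt\"ol\"a, \emph{Hadamard's formula and
couplings of SLEs with free field}, Probab. Theory Related Fields 155
(2013).

\bibitem{JKO} V. V. Jikov, S. M. Kozlov, O. A. Oleinik,
\emph{Homogenization of differential operators and integral functionals},
Springer, 1994.

\bibitem{LSW} W. Littman, G. Stampacchia, H. F. Weinberger, \emph{Regular
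points for elliptic equations with discontinuous coefficients}, Ann. Scuola
Norm. Sup. Pisa 17 (1963).

\bibitem{Lu} T. Lupu, \emph{From loop clusters and random interlacements to
the free field}, Ann. Probab. 44 (2016).

\bibitem{LW} T. Lupu, W. Werner, \emph{The random pseudo-metric on a graph
defined via the zero-set of the Gaussian free field on its metric graph},
Probab. Theory Related Fields 171 (2018).

\bibitem{MS} N. Makarov, S. Smirnov, \emph{Off-critical lattice models and
massive SLEs}, XVIth International Congress on Mathematical Physics, World
Scientific, 2010.

\bibitem{Pa} L. Papon, \emph{Massive $\mathrm{SLE}_4$, massive
$\mathrm{CLE}_4$ and the massive planar GFF}, preprint, 2023.

\bibitem{Po} Ch. Pommerenke, \emph{Boundary behaviour of conformal maps},
Springer, 1992.

\bibitem{PW} E. Powell, H. Wu, \emph{Level lines of the Gaussian free field
with general boundary data}, Ann. Inst. Henri Poincar\'e Probab. Stat. 53
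(2017).

\bibitem{SS1} O. Schramm, S. Sheffield, \emph{Contour lines of the
two-dimensional discrete Gaussian free field}, Acta Math. 202 (2009).

\bibitem{SS2} O. Schramm, S. Sheffield, \emph{A contour line of the
continuum Gaussian free field}, Probab. Theory Related Fields 157 (2013).

\bibitem{WW} M. Wang, H. Wu, \emph{Level lines of Gaussian free field I:
zero-boundary GFF}, Stochastic Process. Appl. 127 (2017).

\end{thebibliography}

\end{document}
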